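\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Breaking Points of Divisor Methods and the Size of the House}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A stationary divisor method distributes $H$ seats among $n$ states by rounding scaled populations at a threshold $\delta$. The values of $\delta$ at which the outcome changes are its \emph{breaking points}. Cembrano, Correa, Schmidt-Kraepelin, Tsigonias-Dimitriadis, and Verdugo showed that, for unrestricted $H$, their worst-case number has the order of $K(n)$, the complexity of a level in an arrangement of $n$ lines. They asked for bounds in both $n$ and $H$, and we give such bounds.

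For populations within a constant factor of each other, the worst case is $\Theta(H)$ when $H/n$ lies between a constant and $2^{\sqrt{\log n}}$. This range is nearly optimal: the worst case is $o(H)$ once $H/n\ge 2^{C\sqrt{\log n}\log\log n}$.

For arbitrary populations and every pair $(n,H)$, there are instances with $N\cdot 2^{(\log N)^{1-o(1)}}$ breaking points, where $N=\min\{n,H\}$. Already for $H=n$, this exceeds the best lower bound in the literature for any house size. Nevertheless, a new upper bound shows that the order $K(n)$ cannot be attained with $H=O(n)$.
\end{abstract}

\section{Introduction}

Many parliaments are filled by a divisor method. All populations are multiplied by one factor and rounded, and the factor is tuned until the rounded values add up to the house size \cite{BY}. A \emph{stationary} method rounds up when the fractional part exceeds a fixed $\delta\in[0,1]$. The values $0$, $1/2$, and $1$ give the methods of Adams, Webster, and Jefferson. Raising $\delta$ favors large states \cite{MOP}, so it matters how many different outcomes the choice of $\delta$ can produce.

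Cembrano et al.~\cite{CCSTV} measure this by the number of breaking points. Their main theorem says that the worst case over instances with $n$ states is $\Theta(K(n))$, where $K(n)$ is the largest number of vertices on a level in an arrangement of $n$ lines. Their lower bound has no control over the house size, whereas a real parliament has only a moderate number of seats per state. They leave open the problem of bounding the number of breaking points in both $n$ and $H$.

\subsection{Our Contribution and Techniques}

Let $B(n,H)$ be the largest number of breaking points with $n$ states and $H$ seats, and let $N=\min\{n,H\}$. In Section~\ref{sec:general} we prove, as Theorem~\ref{thm:general}, that
\[
N\cdot 2^{(\log N)^{1-o(1)}}\ \le\ B(n,H)\ =\ O\Big(\min_{1\le s\le N}\frac Ns\big(H+K(6s)\big)\Big).
\]
The two bounds together show that the equivalence in \cite{CCSTV} fails for small houses (Corollary~\ref{cor:gap}).

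The difficulty in the lower bound is that a state must already hold $t$ seats before it can compete for its $(t+1)$-st. Geometrically, we need many $k$-sets in a point set with integer abscissas, where a point costs as much as its abscissa. We construct sets in which almost all points lie in the two extreme columns and the few other points are reused very often. We then run many copies of such a set, which share the cost of the expensive column.

These instances contain states of very different sizes. In Section~\ref{sec:balanced} we consider populations within a constant factor of each other, where the upper bound $O(H)$ is easy. Theorem~\ref{thm:balanced} shows that this bound is tight up to a threshold at $\log(H/n)=(\log n)^{1/2+o(1)}$, and is not tight beyond it. The main step is an encoding argument for levels of lines with small integer slopes. It shows that, among arrangements attaining the trivial bound for such slopes, a construction of T\'oth's type is optimal up to a factor $O(\log\log n)$ in the exponent.

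\subsection{Related Work}

The closest work is \cite{CCSTV}. We use its geometric viewpoint and its observation that a state's lower seats become permanent. Jones, Ohlinger, and Wilson \cite{JOW} count the seat sequences that stationary methods generate over all house sizes, which is a different quantity.

Dey \cite{Dey} proved $K(n)=O(n^{4/3})$. Two preprints from 2026 improve this to $O(n^{4/3-\varepsilon})$ \cite{OAI} and to $n^{1+o(1)}$ \cite{Gu}. The latter gives $B(n,H)\le N^{1+o(1)}$; our results concern the factor hidden in the $o(1)$, and we use neither preprint. The best lower bound in the literature is $K(n)\ge n\,2^{\Omega(\sqrt{\log n})}$, due to T\'oth \cite{Toth} and simplified by Nivasch \cite{Niv}. Kov\'acs and T\'oth \cite{KT} obtained it for dense point sets. For pseudolines, Holmsen and Lee \cite{HL} recently proved a polynomially superlinear lower bound.

Several of our ingredients come from earlier work. Lemma~\ref{lem:double} is a symmetric version of the recursive step of T\'oth and Nivasch. The lines in Lemma~\ref{lem:share} are the quadratic-residue example of Green and Ruzsa \cite{GR} for the arithmetic Kakeya problem. Our tokens trace the concave chains of \cite{AACS,Dey}. The encoding in Section~\ref{sec:encoding} is inspired by multiscale proofs of projection theorems \cite{HS}.

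\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $[n]=\{1,\dots,n\}$. An instance is a pair $(p,H)\in\NN^n\times\NN$. Its outcome at $\delta\in[0,1]$ is the set of all $x\in\NN_0^n$ with $\sum_i x_i=H$ for which some multiplier $\lambda>0$ satisfies
\[
x_i-1+\delta\le\lambda p_i\le x_i+\delta\qquad\text{for all }i\in[n].
\]
The \emph{breaking points} are the endpoints of the maximal open subintervals of $[0,1]$ on which the outcome is constant. For $\rho>1$, we define $B_\rho(n,H)$ like $B(n,H)$, but over instances with $\max_i p_i\le\rho\min_i p_i$.

\paragraph{Seats as points.}
For $t\in\NN_0$, the \emph{seat} $(i,t)$ is the $(t+1)$-st seat of state $i$, and $t$ is its \emph{index}. The method awards the $H$ seats with the smallest values of $\ell_{i,t}(\delta)=(t+\delta)/p_i$. We draw the seat $(i,t)$ as the point $(t,-p_i)$. A \emph{ruler} is a line $y=-(x+\delta)/\lambda$ with $\lambda>0$ and $0<\delta<1$. The seat $(i,t)$ lies below this ruler exactly when $\ell_{i,t}(\delta)<\lambda$. The following two lemmas are proved in Appendix~\ref{app:prelim}.

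\begin{lemma}\label{lem:rulers}
Consider $n$ positive real populations and a finite sequence of rulers with increasing slopes. Suppose that each ruler avoids all seats and has exactly $H$ seats below it, and that the set of these seats changes $E$ times. Then $B(n,H)\ge E$. If $\max_i p_i<\rho\min_i p_i$, then $B_\rho(n,H)\ge E$.
\end{lemma}

\paragraph{Transfers and tokens.}
For generic real populations, the apportionment changes by \emph{transfers} as $\delta$ grows. A transfer happens at a ruler through exactly two seats, one of which is given up while the other is awarded. We place a \emph{token} on each awarded seat and let the transfers move the tokens.

\begin{lemma}\label{lem:tokens}
An instance with $b$ breaking points has arbitrarily small generic perturbations that undergo at least $b-2$ transfers in a closed subinterval of $(0,1)$. These transfers have the following properties.
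\begin{enumerate}[label=(\alph*),nosep]
\item Their multipliers increase strictly, and each moves a token to a seat of larger index.
\item Once a seat takes part in a transfer, all lower seats of its state stay awarded and take part in no further transfer.
\item At most $N$ tokens move, and at most $2N$ seats take part in transfers.
\end{enumerate}
\end{lemma}

The transfers are vertices of one level in the arrangement of the lines $\ell_{i,t}$ of the participating seats. Hence $B(n,H)\le K(2N)+2$.

\section{Breaking Points for an Arbitrary House Size}\label{sec:general}

\begin{theorem}\label{thm:general}
Let $n,H\in\NN$ and $N=\min\{n,H\}$.
\begin{enumerate}[label=(\roman*)]
\item For every $s\in[N]$, we have $B(n,H)=O\big(\frac Ns(H+K(6s))\big)$.
\item For large $N$, we have $B(n,H)\ge N\cdot2^{(\log N)^{1-\eta}}$, where $\eta=O\big(\sqrt{\log\log\log N/\log\log N}\big)$.
\end{enumerate}
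\end{theorem}

The most natural two-parameter form of the theorem in \cite{CCSTV} would be $B(n,H)=\Theta(K(N))$. The following consequence, proved in Appendix~\ref{app:general}, shows that this is false.

\begin{corollary}\label{cor:gap}
Let $0<\varepsilon<1$ and $n\le H(n)\le n\,2^{(\log n)^{1-\varepsilon}}$. Then $\liminf_{n\to\infty}B(n,H(n))/K(n)=0$.
\end{corollary}

\subsection{Upper Bound for a Given House Size}

\begin{proof}[Proof of Theorem~\ref{thm:general}(i)]
We count the transfers of Lemma~\ref{lem:tokens}. Let $t=\lceil H/s\rceil$, and call a seat \emph{high} if its index is at least $t$. At most $Nt=O(NH/s)$ transfers start at a seat that is not high. All other transfers join two high seats.

By (b), a state with a participating high seat ends with at least $t$ seats. There are thus at most $s$ such states. Cut the sequence of transfers into stretches, closing a stretch as soon as at least $s$ seats have participated for the first time in it. By (c), there are at most $3N/s$ stretches. By (b), each state has at most one seat that participates both before and during a given stretch. A stretch therefore involves at most $s+(s+1)$ high seats.

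Fix a stretch and take the lines $\ell_{i,t'}$ of these high seats. The number of them carrying a token never decreases, so it increases at most $2s+1$ times. For each increase, add a steep line that passes below all earlier transfers and above all later ones. Now every transfer between two high seats in the stretch is a vertex with the same number of lines below it. There are at most $4s+2\le6s$ lines, so the stretch contains at most $K(6s)$ such transfers.
\end{proof}

\subsection{Sweeps with Few Inner Points}

\begin{definition}
A \emph{sweep} on an interval $[a,b]$ with integer ends consists of a finite multiset of points with integer abscissas in $[a,b]$ and a sequence of affine functions $f_0,\dots,f_r$, called its \emph{lines}, such that:
\begin{enumerate}[label=(S\arabic*),nosep]
\item each difference $f_i-f_{i-1}$ is negative at $a$ and positive at $b$;
\item the lines avoid the points, and all have the same number of points below them;
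\item the columns $x=a$ and $x=b$ contain the same number $\Phi$ of points.
\end{enumerate}
The points on $x=a$ are \emph{sources}, those on $x=b$ are \emph{sinks}, and the other $Z$ points are \emph{inner}. The sweep has \emph{width} $b-a$, \emph{capacity} $\Phi$, and \emph{load} $Z/\Phi$. Its \emph{score} is the number of $i$ for which $f_{i-1}$ and $f_i$ have different points below them.
\end{definition}

Unless stated otherwise, we translate sweeps so that $a=0$. The \emph{trivial sweep} of capacity $\Phi$ has the points $(0,\frac12-i)$ and $(1,i-\frac12)$ for $i\in[\Phi]$, and the lines $i(2x-1)$ for $0\le i\le\Phi$. It has width $1$, load $0$, and score $\Phi$. We use three operations.

\paragraph{Padding.} Adding sources or sinks above all lines affects neither (S1), (S2), nor the score.

\paragraph{Widening.} Property (S1) persists on any larger interval. A source lies below an initial segment of the lines, so we can move it to the new left end and keep it below exactly the same lines. Sinks are moved in the same way. If only the left end changes, the sinks stay in place.

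\paragraph{Superposition.} Let $g_1,\dots,g_q$ be affine functions satisfying (S1), and let $\epsilon>0$ be small. Replace each point $(x,y)$ by the points $(x,v+\epsilon y)$, one for each \emph{distinct} value $v$ among $g_1(x),\dots,g_q(x)$. Take the lines $g_s+\epsilon f_i$ in lexicographic order of $(s,i)$. They satisfy (S1). The point $(x,v+\epsilon y)$ lies below $g_s+\epsilon f_i$ exactly when
\[
v<g_s(x),\qquad\text{or}\qquad v=g_s(x)\ \text{ and }\ y<f_i(x).
\]
Thus, for fixed $s$, the number of points below the lines is constant and all changes of the original sweep are reproduced. To obtain (S2), it remains to compare different values of $s$.

\begin{lemma}\label{lem:double}
Given $q\in\NN$ and a sweep of width $w$, capacity $\Phi$, and score $E$, there is a sweep of width $2w$, capacity $q\Phi$, and score at least $2qE$. Its inner points are $\Phi$ points of abscissa $w$ and, for each given inner point of abscissa $x$, a total of $2q$ points of abscissa $x$ or $2w-x$.
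\end{lemma}

\begin{proof}
Replace each point $(x,y)$ by $(x,w-x+\epsilon y)$ and its mirror image in the column $x=w$, keeping each former sink only once. Take the lines $w-x+\epsilon f_i(x)$, followed by their mirror images in reverse order. For small $\epsilon$, these satisfy (S1) on $[0,2w]$. All points with $x>w$ lie above the first group of lines, and all points with $x<w$ lie above the second. Hence (S2) holds, and we have a symmetric sweep of capacity $\Phi$ and score at least $2E$.

Now superpose along $g_s(x)=s(x-w)$ for $s\in[q]$. The points on $x=w$ are shared by all copies. Of the points outside copy $s$, those below its lines are the left halves of the later copies and the right halves of the earlier copies. All halves have the same size, so (S2) holds.
\end{proof}

Lemma~\ref{lem:double} shares the points of one column. The next lemma shares many columns at once. For an integer $M\ge4$, let $Q(M)$ be the product of the first $\lceil5\log M\rceil$ odd primes. Then $Q(M)>M$, and Chebyshev's bound gives $\log Q(M)=O(\log M\log\log M)$.

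\begin{lemma}\label{lem:share}
Let $Q=Q(M)$ and $w\in\NN$. Given a sweep on $[-Qw,Qw]$ with capacity $\Phi$, score $E$, and $Z$ inner points, there is a sweep on the same interval with capacity $Q\Phi+Q^2Z$ and score at least $QE$. Its inner points are copies of the given ones, with unchanged abscissas. Each inner point has at most $Q$ copies, and at most $Q/M$ copies if its abscissa lies in $\{0,w,\dots,Mw\}$.
\end{lemma}

\begin{proof}
Superpose along
\[
g_s(x)=sx/w+(s^2\bmod Q),\qquad s=0,\dots,Q-1.
\]
Consecutive functions differ by $x/w+c$ with $|c|<Q$, so they satisfy (S1).

Let $\xi\in\{0,\dots,M\}$. The value $g_s(\xi w)$ is an integer in $[0,(M+1)Q)$ congruent to $s^2+s\xi$ modulo $Q$. Modulo an odd prime $\pi$, this quadratic in $s$ takes $(\pi+1)/2\le2\pi/3$ values. The number of distinct values $g_s(\xi w)$ is therefore at most $(M+1)Q(2/3)^{5\log M}\le Q/M$.

Let $c_s$ be the number of points below the lines of copy $s$. The sources of later copies and the sinks of earlier copies contribute $(Q-1)\Phi$ to every $c_s$. Copy $s$ itself contributes a constant, and the remaining inner points contribute between $0$ and $QZ$. Hence $|c_{s+1}-c_s|\le QZ$.

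If $c_{s+1}>c_s$, insert $c_{s+1}-c_s$ sources between the last line of copy $s$ and the first line of copy $s+1$. If $c_{s+1}<c_s$, insert $c_s-c_{s+1}$ sinks between these two lines. This establishes (S2) with at most $Q^2Z$ new points, and padding gives the stated capacity.
\end{proof}

Lemma~\ref{lem:share} is efficient only if the load is already well below $1/Q$. We arrange this by recursion. Fix a sufficiently large integer $k$ and define
\[
\Lambda_0=2,\quad \Lambda_{r+1}=2Q(\Lambda_r^k),\qquad
D_0=2,\quad D_{r+1}=D_r^k/2,\qquad \beta_r=\Lambda_r^{-4}.
\]
Note that $2\le D_r\le\Lambda_r$. Further, let
\[
S_0=\Lambda_1^4,\qquad S_{r+1}=2\,Q(\Lambda_r^k)^{d_r}S_r^k,\qquad\text{where }
d_r=\Big\lceil\frac{4\log\Lambda_{r+2}}{k\log\Lambda_r}\Big\rceil .
\]

\begin{lemma}\label{lem:recursion}
Let $r\ge0$. Every sweep of width $w$, capacity $\Phi$, score $E$, and load at most $\beta_r$ can be turned into a sweep of width $\Lambda_rw$, capacity $S_r\Phi$, and score at least $D_rS_rE$, whose inner points are of two kinds:
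\begin{enumerate}[label=(\roman*),nosep]
\item for each given inner point of abscissa $x$, at most $D_rS_r$ \emph{descendants}, with abscissas congruent to $\pm x$ modulo $w$;
\item at most $\beta_{r+1}S_r\Phi$ \emph{new} points, with abscissas divisible by $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r=0$, apply Lemma~\ref{lem:double} with $q=S_0$. Suppose the statement holds for $r$, and take a sweep of load at most $\beta_{r+1}$. Write $M=\Lambda_r^k$, $Q=Q(M)$, and $d=d_r$.

Apply the statement for $r$ a total of $k$ times. Call a point new if it is created in one of these applications or descends from such a point. All new points have abscissas divisible by $w$. After $j\le k$ applications, the load is at most
\[
(D_r^j+D_r^{j-1}+\dots+1)\beta_{r+1}\le2M\beta_{r+1}\le\Lambda_{r+1}^{-3}\le\beta_r,
\]
so every application is allowed. We obtain a sweep on $[0,Mw]$ with capacity $\Phi'=S_r^k\Phi$ and $Z'\le\Phi'/Q^3$ inner points.

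Widen it to $[-Qw,Qw]$ and apply Lemma~\ref{lem:share} $d$ times. After $i$ applications there are at most $Q^iZ'$ inner points, so the final capacity is at most $Q^d(\Phi'+dQZ')$. Since $k\le\log Q$, we have $d=O(\log^3Q)$, and thus $d\le Q^2$ for large $k$. The capacity is therefore at most $2Q^d\Phi'=S_{r+1}\Phi$, and we pad it to this value.

The score has been multiplied by at least $Q^d(D_rS_r)^k=D_{r+1}S_{r+1}$, and each given inner point has at most this many descendants. There are at most $(Q/M)^d\Phi'\le\beta_{r+2}S_{r+1}\Phi$ new points. Translating by $Qw$ completes the proof.
\end{proof}

Starting from a trivial sweep and choosing $k$ and $r$ suitably gives the following. The calculation is in Appendix~\ref{app:general}.

\begin{proposition}\label{prop:sweeps}
For every large $X$, there are $w,S\in\NN$ with $100wS\le X$ and a number $D\ge2^{(\log X)^{1-\eta}}$, where $\eta=O\big(\sqrt{\log\log\log X/\log\log X}\big)$, with the following property. For every multiple $\Phi$ of $S$, there is a sweep of width $w$, capacity $\Phi$, load at most $1/w$, and score at least $D\Phi$.
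\end{proposition}

\subsection{Lower Bound for a Given House Size}

We run the sweep $w$ times. Each round uses fresh states for the sources and the inner points, while the same states serve as sinks in all rounds.

\begin{proof}[Proof of Theorem~\ref{thm:general}(ii)]
Apply Proposition~\ref{prop:sweeps} with $X=N$, and choose $\Phi$ with $N/200\le w\Phi\le N/100$. Delete the sources that lie on the same side of all lines. Let $T=\lfloor H/(10\Phi)\rfloor$, so that $T\ge10w$ and $T\ge H/(11\Phi)$. For $j\in[w]$, choose a generic $\delta_j$ very close to $j/(4w)$, and let
\[
\lambda_j=T+j+\delta_j,\qquad F_j(x)=-(x+\delta_j)/\lambda_j .
\]
Both $\lambda_j$ and $\delta_j/\lambda_j$ increase with $j$.

\emph{The rounds.} For round $j$, widen the sweep on the left to width $T+j$ and place it on $[0,T+j]$. For each of its points $(x,y)$, create a state of population $-F_j(x)-\epsilon y$. The seat of index $x$ of this state is the point $(x,F_j(x)+\epsilon y)$. For a sink, the population is $1-\epsilon y$ in every round, and we create this state only once. The rulers of round $j$ are $F_j+\epsilon f$, where $f$ runs over the lines of the widened sweep.

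Consider the limit $\epsilon\to0$. A state created in round $j$ that is not a sink has a limit population $p\ne1$. For $j'\ne j$, the number
\begin{equation}\label{eq:position}
\lambda_{j'}p-\delta_{j'}=(T+j')p+(p-1)\delta_{j'}
\end{equation}
is not an integer, by genericity. So, for small $\epsilon$, the only seats that change sides during a round are the points of its sweep. In particular, all rulers of a round have the same number of seats below them.

There are at most $w\Phi$ source states, and each holds at most one seat. There are at most $2\Phi$ sink and inner states, since the load is at most $1/w$. Each of them has a limit population in $[1/2,1]$ and holds at most $T+w+1$ seats. Together, all these states hold at most $3\Phi T\le H/2$ seats. Add one state of generic population that brings the total in round $w$ to exactly $H$; its population exceeds $1$. Let $C_j$ be the resulting total in round $j$.

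\emph{Equalizing the totals.} No state loses a seat between the last ruler of one round and the first ruler of the next. For limit populations $p\ge1/2$, this holds because \eqref{eq:position} increases strictly with $j'$. A source of round $j$ holds one seat up to the first ruler of that round and none from its last ruler on. Hence $C_1\le\dots\le C_w=H$.

For each $j<w$, add $C_{j+1}-C_j$ states with populations strictly between $\delta_j/\lambda_j$ and $\delta_{j+1}/\lambda_{j+1}$. They hold one seat in rounds $1,\dots,j$ and none afterwards. Now every ruler has exactly $H$ seats below it.

\emph{The number of states.} From round $1$ to round $w$, sources gain nothing. Each of the other at most $3\Phi$ states counted in $C_j$ gains at most $wp+1$ seats, where $p$ is its limit population. Such a state holds at least $\lambda_wp-1$ seats in round $w$, so these populations sum to at most $(H+3\Phi)/T\le12\Phi$. Thus $C_w-C_1\le15w\Phi$, and we have used at most $19w\Phi\le n$ states. Give the remaining states populations so small that they receive no seat from any of our rulers.

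The slopes of the rulers increase, and the set below them changes at least $wD\Phi\ge DN/200$ times. Lemma~\ref{lem:rulers} finishes the proof, the factor $200$ being absorbed into $\eta$.
\end{proof}

\section{A Threshold for States of Comparable Size}\label{sec:balanced}

By Theorem~\ref{thm:general}, the number of breaking points can be far larger than $H$. This is impossible when the populations are comparable. We now determine, almost exactly, when the order $H$ is attained.

\begin{theorem}\label{thm:balanced}
Fix $\rho>1$ and write $\mu=H/n$. There are constants $c,C>0$ such that the following hold, with all constants depending only on $\rho$.
\begin{enumerate}[label=(\roman*)]
\item If $C\le\mu\le2^{\sqrt{\log n}}$, then $B_\rho(n,H)=\Theta(H)$.
\item If $C\le\mu\le n$, then $B_\rho(n,H)=O(H)$ and also
\[
B_\rho(n,H)=O\Big(H\,(\log n)^7\,2^{-c(\log\mu)^2/(\log n\log\log n)}\Big).
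\]
\end{enumerate}
In particular, $B_\rho(n,H)=o(H)$ as $n\to\infty$ whenever $\log\mu\ge C\sqrt{\log n}\,\log\log n$.
\end{theorem}

For $\mu>n$, the last assertion follows from $B(n,H)\le K(2n)+2=O(n^{4/3})$ \cite{Dey}.

\subsection{The Linear Range}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}(i)]
For the upper bound, let $\mu\ge1$ and apply Lemma~\ref{lem:tokens}. At any transfer, some state has at most $\mu$ seats and thus satisfies $\lambda p_j\le\mu+1$. The perturbed populations are within a factor $2\rho$ of each other. Hence every participating seat has index at most
\begin{equation}\label{eq:m}
m=\lceil2\rho(\mu+1)\rceil .
\end{equation}
At most $n$ tokens move, each at most $m$ times. So there are at most $nm=O(H)$ transfers.

For the lower bound, let $\alpha\le1/2$ be a small constant depending on $\rho$, and let $w=2^j$ be the largest power of two not exceeding $\alpha\mu$. Then $j\le\sqrt{\log n}-1$ and $w^j\le n/8$, as we may assume $n\ge16$. Apply Lemma~\ref{lem:double} $j$ times, with $q=w$, to a trivial sweep. Each application doubles the load and adds $1/w$ to it. The result has width $w$, load at most $1$, and score at least $w\Phi$. Its capacity $\Phi$ can be any multiple of $w^j$. We choose $n/12\le\Phi\le n/6$, so the sweep has at most $n/2$ points.

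For each point $(x,y)$, create a state of population $\lfloor\mu\rfloor+x+\frac12-\epsilon y$. Use the rulers
\[
-(x+\tfrac12)+\epsilon f_i(x-\lfloor\mu\rfloor).
\]
These states hold a constant total number of seats, and each holds a number within $w+1$ of $\mu$. Divide the remaining seats as evenly as possible among the other states, of which there are at least $n/2$. Give each of them a population equal to its number of seats.

All populations lie within $w+2$ of $\mu$, so their ratio is below $\rho$ when $\alpha$ is small and $C$ is large. Lemma~\ref{lem:rulers} gives $B_\rho(n,H)\ge w\Phi\ge\alpha H/24$.
\end{proof}

\subsection{Upper Bound Beyond the Threshold}\label{sec:encoding}

Theorem~\ref{thm:balanced}(ii) follows from the bound $O(H)$ above and the next proposition, applied with $m$ as in \eqref{eq:m}.

\begin{proposition}\label{prop:encoding}
In the setting of Lemma~\ref{lem:tokens}, suppose that all participating seats have index at most $m$, where $2^8\le m\le n^2$. Then, for an absolute constant $c>0$, the number $E$ of transfers satisfies
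\[
E=O\Big(nm\,(\log n)^7\,2^{-c(\log m)^2/(\log n\log\log n)}\Big).
\]
\end{proposition}

We describe a typical transfer by naming a seat that its token visited shortly before, and then locating the transfer in time. The straightness of the lines leaves few candidates at each stage, so the description is short.

\begin{proof}
The \emph{length} $|e|\ge1$ of a transfer $e$ is the increase in index. All lengths sum to at most $nm$. Let $F=nm/E\ge1$ and $g=\lfloor\log m\rfloor\le2\log n$. We may assume $F<2^{g/4}/8$, since otherwise we are done.

\paragraph{Paths.}
Number the transfers $1,\dots,E$. If $e$ happens at $(\delta_e,\lambda_e)$, let its \emph{time} be $\sigma_e=-1/\lambda_e$, and let $y_e=-\delta_e/\lambda_e$. The times increase strictly. Represent the seat $(i,t)$ by the function $L(\sigma)=-p_i-t\sigma$, so that
\[
L(\sigma_e)-y_e=(t+\delta_e)/\lambda_e-p_i.
\]
Both seats of $e$ have value $y_e$ at $\sigma_e$, and every seat carrying a token has value at most $y_e$ there. By following its current seat, each token therefore traces a continuous concave function, its \emph{path}, which is at most $y_e$ at $\sigma_e$ for every $e$.

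\paragraph{Blocks.}
Let $J=\lceil\log E\rceil=O(\log n)$. For $0\le j\le J$, cut the transfers into \emph{$j$-blocks} of $2^j$ consecutive transfers, the last one possibly shorter. A block $A=\{e,\dots,e'\}$ occupies the time interval $[\sigma_e,\sigma_{e'+1})$, where $\sigma_{E+1}>\sigma_E$ is arbitrary. Let $\tau(A)>0$ be the duration of this interval, and let $\dist$ denote the distance between such intervals. For $j$-blocks $A,A'$, put
\[
\gamma(A,A')=\min\Big\{1,\frac{\tau(A')}{\dist(A,A')}\Big\},\qquad
\Gamma(A)=\sum_{A':\,\tau(A')\le\tau(A)}\gamma(A,A')\ \ge1,
\]
with $\gamma=1$ at distance zero.

Fix $A'$. On either side of it, the $i$-th block of duration at least $\tau(A')$ is at distance at least $(i-1)\tau(A')$. So $A'$ contributes $O(\log n)$ to $\sum_A\Gamma(A)$. Write $A_j(e)$ for the $j$-block containing $e$. Since $2^j\lceil E/2^j\rceil\le3E$, we obtain
\begin{equation}\label{eq:crowd}
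\sum_e\Gamma(A_j(e))=O(E\log n)\qquad\text{for every }j.
\end{equation}

The \emph{progress} of a token in a block is the total length of its transfers in that block. A seat is \emph{$b$-attached} to a block if, during the block, it is left by a token whose progress in the block is less than $2^{b+1}$.

\begin{claim}\label{cl:transversal}
Let $A,A'$ be $j$-blocks, and let a token have progress less than $2^{b+1}$ in $A$. If it leaves two seats during $A$ that are both $b$-attached to $A'$, then their indices differ by at most $2^{b+1}\gamma(A,A')$.
\end{claim}

\begin{proof}
Let $L,L'$ represent the two seats, and let $\Delta$ be the difference of their indices. Since $\Delta<2^{b+1}$, we may assume $\dist(A,A')>0$. By concavity of the token's path, $L$ and $L'$ meet at a time within $A$. After exchanging their names if necessary, we thus have $L-L'\ge\Delta\dist(A,A')$ throughout $A'$.

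Some token with progress less than $2^{b+1}$ in $A'$ leaves $L$ during $A'$. Its path touches $L$ there, and its slope stays within $2^{b+1}$ of the slope of $L$. So its path is at least $L-2^{b+1}\tau(A')$ throughout $A'$. Let $e\in A'$ be a transfer that leaves $L'$. At time $\sigma_e$, this path is at most $y_e=L'(\sigma_e)$. Hence $\Delta\dist(A,A')\le2^{b+1}\tau(A')$.
\end{proof}

\paragraph{Anchors and ranks.}
Let $r_j(e)$ be the progress of the token of $e$ in $A_j(e)$, and let $b_j(e)=\lfloor\log r_j(e)\rfloor\le g$. These numbers are nondecreasing in $j$. Call $e$ \emph{short} if $|e|<2^{g/4}$, and let $U$ be the set of integers in $[g/4,g/2]$.

For short $e$ and $u\in U$, let $j(e,u)$ be the largest $j$ with $r_j(e)<2^u$. The \emph{anchor} of $(e,u)$ is the seat held by the token of $e$ just before the block $A_{j(e,u)}(e)$. The token leaves the anchor during this block. The index of the seat left by $e$ exceeds that of the anchor by a number in $\{0,\dots,2^u-1\}$. Moreover, the anchor and the block determine the token, and hence determine $e$ up to $2^u$ possibilities.

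Call $(e,u,j,j')$ \emph{admissible} if $e$ is short, $u\in U$, $0\le j<j'\le J$, and
\[
j'-j\le b_j(e)-u+1.
\]
In this case $b_j(e)\ge u$, so $j>j(e,u)$ and the anchor is $b_j(e)$-attached to $A_j(e)$. The \emph{rank} of the quadruple is the number of $j$-blocks $A'\subseteq A_{j'}(e)$ with $\tau(A')\le\tau(A_j(e))$ to which the anchor is $b_j(e)$-attached.

\begin{claim}\label{cl:rank}
For some $R=O(F\log^5n)$, at least $E/2$ transfers are short and occur in no admissible quadruple of rank greater than $R$.
\end{claim}

\begin{proof}
Fix $u,j,j'$, a $j$-block $A$, and a token with progress $r\ge1$ in $A$. Put $b=\lfloor\log r\rfloor$, and suppose $j'-j\le b-u+1$. The transfers of this token leave seats of distinct integer indices. By Claim~\ref{cl:transversal}, at most $2^{b+1}\gamma(A,A')+2^u$ of its short transfers in $A$ have an anchor that is $b$-attached to a given block $A'$. There are at most $2^{j'-j}$ relevant blocks $A'$. The ranks of these transfers therefore sum to at most
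\begin{equation}\label{eq:ranks}
2^{b+1}\Gamma(A)+2^{u+j'-j}\le4r\,\Gamma(A).
\end{equation}

At most $nm/2^{g/4}\le E/8$ transfers are not short. By \eqref{eq:crowd}, for a suitable $\Gamma_0=O(\log^2n)$, at most $E/8$ transfers have $\Gamma(A_j(e))>\Gamma_0$ for some $j$. Discard both kinds. Sum \eqref{eq:ranks} over all tokens, all blocks with $\Gamma(A)\le\Gamma_0$, and the $O(\log^3n)$ triples $(u,j,j')$. The admissible quadruples of the remaining transfers have total rank $O(nm\log^5n)=O(EF\log^5n)$. By Markov's inequality, a suitable $R$ excludes at most $E/8$ further transfers.
\end{proof}

A \emph{descent} for $(e,u)$ is a sequence $J=j_0>j_1>\dots>j_v=j(e,u)+1$ in which every $(e,u,j_i,j_{i-1})$ is admissible. It has $v$ steps. If $j(e,u)=J$, we use the empty descent.

\begin{claim}\label{cl:descent}
For some integer $W=O(\log n\log\log n/g)$ with $W\ge1$, every short transfer has a descent of at most $W$ steps for some $u\in U$.
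\end{claim}

\begin{proof}
Fix $e$ and $u$. The values $j>j(e,u)$ are those with $b_j(e)\ge u$. Group them by the integer $s$ with $2^s\le b_j(e)-u+1<2^{s+1}$. There are $O(\log g)$ groups, each consisting of consecutive values. Visit the top and the bottom of group $s$, and every $2^s$-th value in between. This is a descent, and its number of steps is at most
\[
O(\log g)+\sum_{j:\,b_j(e)\ge u}\frac{2}{b_j(e)-u+1}.
\]
Summed over $u\in U$, each $j$ contributes $O(\log g)$ to the second term. Since $|U|\ge g/8$, some $u$ needs only $O(\log g+J\log g/g)$ steps. The claim follows from $g,J=O(\log n)$.
\end{proof}

\paragraph{The encoding.}
Take a transfer $e$ as in Claim~\ref{cl:rank}, and choose $u$ and a descent as in Claim~\ref{cl:descent}. Record $u$, the anchor, and the number of steps. By Lemma~\ref{lem:tokens}(c), there are at most $2n$ possible anchors.

For a step from $j'$ to $j$, list the $j$-blocks inside $A_{j'}(e)$ to which the anchor is $b_j(e)$-attached. Order them by increasing duration, breaking ties by time. Record $j$, $b_j(e)$, and the position of $A_j(e)$ in this list. The position is at most $R$. Given the anchor and $A_{j'}(e)$, these data determine $A_j(e)$.

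There is only one $J$-block, so the records determine $A_{j(e,u)+1}(e)$. Record which half of it is $A_{j(e,u)}(e)$, or else that $j(e,u)=J$. Finally, select $e$ among the at most $2^u\le2^{g/2}$ remaining possibilities.

Let $Y=C_0F\log^7n$, with $C_0$ a large constant. Each step has at most $Y$ possible records. So do $u$, the number of steps, and the choice of the half, taken together. Therefore
\[
\frac{n2^g}{2F}\le\frac E2\le2n\cdot2^{g/2}\cdot Y^{W+1},
\]
which gives $2^{g/2}\le Y^{W+2}$. We conclude that $\log Y=\Omega\big(g^2/(\log n\log\log n)\big)$, which is the claimed bound on $E=nm/F$.
\end{proof}

\section{Discussion}

The effect of the house size depends on how unequal the states are. For comparable states, the worst case is linear in $H$ until $\log(H/n)$ reaches $(\log n)^{1/2+o(1)}$. For unequal states, one seat per state on average already allows $n\,2^{(\log n)^{1-o(1)}}$ breaking points.

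Two gaps remain. The two sides of the threshold in Theorem~\ref{thm:balanced} differ by a factor $O(\log\log n)$ in $\log(H/n)$. We have also not determined the exact order of $B(n,n)$. Corollary~\ref{cor:gap} separates it from $K(n)$ along a sequence of values of $n$, and we do not know whether the ratio tends to zero.

\appendix

\section{Proofs Deferred from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:rulers}]
The hypotheses are open conditions. We may therefore take the populations rational and then scale them to integers. Each ruler certifies that its set of seats is the unique output on an open interval of values of $\delta$.

If two rulers cut off the same set, their convex combinations cut off this set for every intermediate slope. For a given slope, at most one set of $H$ seats can be cut off. So a set never reappears after it has changed. There are thus $E+1$ distinct outcomes on open intervals, and at least $E$ breaking points.
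\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tokens}]
In each of the $b-1$ intervals between consecutive breaking points, choose a value of $\delta$ at which no two distinct lines $\ell_{i,t}$ with $t\le H$ meet. The outcome there consists of one vector and its permutations among states of equal population. Two such outcomes are equal or disjoint.

Consecutive ones are not equal. Indeed, suppose that $x$ is output on both sides of a breaking point $\tau\in(0,1)$. Then the inequalities $\ell_{i,x_i-1}\le\ell_{j,x_j}$, for $x_i\ge1$, hold near $\tau$. Each is tight at $\tau$ only if its two lines coincide. So the outcome is constant near $\tau$, a contradiction.

After a small generic perturbation, the output at each chosen value belongs to the old outcome. The apportionment thus changes at least $b-2$ times. No ruler passes through three seats, since this would be an integer linear relation among the populations. Hence each change is a transfer.

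(a) The multiplier of a transfer is the $H$-th smallest value $\ell_{i,t}(\delta)$, which increases strictly with $\delta$. If a token moves from $(i,t)$ to $(j,t')$, then $\ell_{i,t}$ is the steeper line, so $p_i<p_j$. Hence $t+\delta=\lambda p_i<\lambda p_j=t'+\delta$.

(b) Suppose that $\lambda p_i\ge t+\delta$ at some moment. Then $\lambda'p_i>t>t-1+\delta'$ at this and every later moment $(\delta',\lambda')$. So all lower seats of state $i$ stay strictly below the ruler.

(c) By the argument for (b), only the highest initial token of a state can move. Hence at most $N$ tokens move. Only the $N$ largest states ever hold a seat. Every participating seat, except possibly the highest one of its state, is occupied at the end, necessarily by a token that has moved. This leaves at most $N+N$ participating seats.
\end{proof}

\section{Proofs Deferred from Section~\ref{sec:general}}\label{app:general}

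\begin{proof}[Proof of Proposition~\ref{prop:sweeps}]
Let $L$ be the largest integer with $L^{L^2+5L}\le\log X$, and let $k=L^L$. Set $w=\Lambda_L$, $S=S_L$, and $D=D_L$. Apply Lemma~\ref{lem:recursion} with $r=L$ to the trivial sweep of capacity $\Phi/S$. The result has width $w$, capacity $\Phi$, load at most $\beta_{L+1}\le1/w$, and score at least $D\Phi$.

Let $h_r=\log\Lambda_r$. Then $h_0=1$ and $h_{r+1}=O(kh_r\log(kh_r))$. If $r\le L$ and $h_r\le L^{(L+3)r}$, then $\log(kh_r)=O(L^2\log L)$. For large $L$, induction therefore gives
\[
h_{r+1}\le L^3kh_r\le L^{(L+3)(r+1)}\qquad(0\le r\le L).
\]
It follows that $\log S_{r+1}\le k\log S_r+6L^3h_{r+2}$ for $r<L$. Since $\log S_0=4h_1$, we get
\[
\log S\le6L^3\sum_{r=0}^Lk^{L-r}h_{r+1}\le6L^3(L+1)L^{(L+3)(L+1)}.
\]
Hence $\log(100wS)\le L^{L^2+5L}\le\log X$ for large $L$.

On the other hand, $\log D_{r+1}=k\log D_r-1$ gives $\log D\ge k^L/2=L^{L^2}/2$. By the maximality of $L$, we have $\log X=L^{L^2+O(L)}$. Thus $\log D\ge(\log X)^{1-O(1/L)}$ and $L=\Theta\big(\sqrt{\log\log X/\log\log\log X}\big)$.
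\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $G(n)=K(n)/n$. Theorem~\ref{thm:general}(ii) and $B(n,n)\le K(2n)+2$ imply
\begin{equation}\label{eq:G}
G(n)\ge2^{(\log n)^{1-o(1)}}.
\end{equation}
Suppose that $B(n,H(n))\ge cK(n)$ for some $c>0$ and all large $n$. Put $q=2^{(\log n)^{1-\varepsilon}}$ and $s=\lfloor n/(6q)\rfloor$. Theorem~\ref{thm:general}(i) gives $G(n)=O(q^2+G(6s))$, and $q^2=o(G(n))$ by \eqref{eq:G}. Hence $G(n)\le CG(6s)$ for a constant $C$ and all large $n$.

Passing from $n$ to $6s$ lowers $\log n$ by at least $(\log n)^{1-\varepsilon}$. After $O((\log n)^\varepsilon)$ such steps we reach a bounded value. Thus $G(n)\le2^{O((\log n)^\varepsilon)}$, contradicting \eqref{eq:G}.
\end{proof}

\end{document}
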